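\documentclass[12pt,twoside,reqno,english]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb,url}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Out}{Out}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Lie}{\mathcal{L}}

\begin{document}
\title{On negatively curved rational homology $5$-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Can a closed negatively curved manifold of dimension greater than three have the rational homology of a sphere? We show that it can, in dimension five. Our examples are iterated cyclic branched covers of a Dehn filling of a hyperbolic $5$-orbifold, which we extract from Martelli's $4$-dimensional pseudo-Anosov homeomorphism. We prove that: (i) rational homology $5$-spheres with a Riemannian metric of negative sectional curvature exist in infinitely many homotopy types; and (ii) for every $m$ prime to $5$, the same holds for $\Z/m$-homology $5$-spheres.
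\end{abstract}

\maketitle

\section{Introduction}
A closed connected $n$-manifold is an \emph{$R$-homology sphere} if its homology with coefficients in the ring $R$ is that of $S^n$. For $m\ge2$, being a $\Z/m$-homology sphere is the same as being an $\F_\ell$-homology sphere for every prime $\ell$ dividing $m$, and it implies being a rational homology sphere. A manifold is \emph{negatively curved} if it carries a smooth Riemannian metric all of whose sectional curvatures are negative.

In dimension $3$, hyperbolic homology spheres are plentiful, by Dehn surgery on knots. In dimension $4$, Thurston asked whether a homology sphere, or at least a rational one, can be aspherical \cite[Problem 4.17]{Kir78}. Rational examples were found by Luo \cite{Luo88} and integral ones by Ratcliffe and Tschantz \cite{RT05}. In every odd dimension there are flat rational homology spheres, see Szczepa\'nski \cite{Szc83}. None of these constructions gives negative curvature above dimension $3$.

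\begin{prob}\label{prob:main}
Is there a negatively curved rational homology sphere of dimension greater than $3$?
\end{prob}

For constant curvature the problem is discussed by Emery \cite{Eme14}, who showed that there are no arithmetic examples in even dimensions greater than $4$. The branched covers of Gromov and Thurston \cite{GT87} have Betti numbers at least those of the closed hyperbolic manifolds that they cover. Neofytidis \cite{Neo24} constructs rational homology spheres of high dimension with hyperbolic fundamental group, but they are not aspherical. As far as we know, no \emph{aspherical} rational homology sphere with word-hyperbolic fundamental group was known in any dimension greater than $3$.

We answer Problem~\ref{prob:main} affirmatively in dimension $5$, in Theorem~\ref{thm:main} below. The examples come from two lemmas. The first is a variant of a classical fact about knots.

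\begin{definition}\label{def:cover}
Let $Y$ be a smooth rational homology $n$-sphere, $n\ge3$, and let $B\subset Y$ be a smoothly embedded rational homology $(n-2)$-sphere. By Alexander duality $H^1(Y\setminus B;\Z)$ is infinite cyclic, and a generator $\alpha$ takes a value $d\neq0$ on a meridian of $B$. For $k$ prime to $d$, the \textbf{cyclic branched cover} $\Sigma_k(Y,B)$ is the closed oriented manifold obtained from the $k$-fold cover of $Y\setminus B$ defined by $\alpha \bmod k$ by putting back a copy of $B$.
\end{definition}

\begin{lemma}\label{lem:cover}
Let $n\in\{3,5\}$, let $\ell$ be a prime, and assume that $Y$ and $B$ are $\F_\ell$-homology spheres. If $k$ is a power of $\ell$, or a large enough prime, then $\Sigma_k(Y,B)$ is defined and is an $\F_\ell$-homology sphere.
\end{lemma}

Let $K\subset S^3$ be the figure-eight knot, and let $E$ be the orbifold with underlying space $S^3$ and cone angle $2\pi/3$ along $K$. This orbifold is Euclidean \cite{Dun88,Zim90}: we have $E=\R^3/\Lambda$, where $\Lambda$ is the space group $P2_13$. The point group of $\Lambda$ is the rotation group of a regular tetrahedron. The rotation axes of $\Lambda$ are pairwise disjoint lines, parallel to the four diagonals of a cube.

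The second lemma provides a hyperbolic orbifold with very little homology. We deduce it from Martelli's description \cite{Mar25} of a cusped hyperbolic $5$-manifold that fibers over the circle; the first such manifolds are due to Italiano, Martelli and Migliorini \cite{IMM23}.

\begin{lemma}\label{lem:orbifold}
There is a hyperbolic $5$-orbifold $O$ of finite volume such that:
\begin{enumerate}[(i)]
\item its singular locus is a totally geodesic $3$-manifold $S$ with cone angle $2\pi/3$, so that its underlying space $|O|$ is a manifold;
\item it has one cusp, whose cross-section is a Riemannian product $E\times S^1$;
\item for $p\in K$, the inclusions of the circle $\{p\}\times S^1$ in $S$ and in $|O|$ induce isomorphisms on $\F_\ell$-homology, for every prime $\ell\ne5$.
\end{enumerate}
\end{lemma}

Truncate the cusp of $|O|$ and glue $S^3\times D^2$ to the boundary $S^3\times S^1$. This gives a closed $5$-manifold $Y$, in which the truncated $S$ and $K\times D^2$ form a closed $3$-manifold $B$. We branch twice, first along $B$ and then along the preimage of $S^3\times\{0\}$. That is, we put
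$$
Y_k=\Sigma_k(Y,B),\qquad Q_k=\Sigma_k(S^3,K)\subset Y_k,\qquad M_{k,q}=\Sigma_q(Y_k,Q_k),
$$
whenever Definition~\ref{def:cover} applies. The two lemmas control the homology of the result.

\begin{coro}\label{cor:homology}
\begin{enumerate}[(i)]
\item If $k$ and $q$ are powers of a prime $\ell\neq5$, then $M_{k,q}$ is defined and is an $\F_\ell$-homology sphere.
\item Let $m\geq2$ be prime to $5$. If $k$ is a large enough prime, and $q$ is a prime that is large enough in terms of $m$ and $k$, then $M_{k,q}$ is defined and is a $\Z/m$-homology sphere.
\end{enumerate}
\end{coro}

It remains to decide which $M_{k,q}$ are negatively curved. An ordinary long Dehn filling of a hyperbolic $5$-manifold is only nonpositively curved, because its core is a flat $3$-manifold \cite{Sch89}. This is the case $k=3$, where $Q_3$ is the Hantzsche--Wendt manifold. For $k\ge4$, however, $Q_k$ is a hyperbolic Fibonacci manifold \cite{HKM98}, and we show that no obstruction is left.

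\begin{theorem}\label{thm:main}
\begin{enumerate}[(i)]
\item For every $k\ge4$ there is $q_0$ such that each $M_{k,q}$ with $q\ge q_0$ that is defined carries a Riemannian metric of negative sectional curvature, invariant under the deck group $\Z/q$.
\item For every $m\ge2$ prime to $5$ there are infinitely many negatively curved $\Z/m$-homology $5$-spheres, no two of which are homotopy equivalent. In particular, there are infinitely many negatively curved rational homology $5$-spheres.
\end{enumerate}
\end{theorem}

For example, $M_{4,2^j}$ is a negatively curved $\Z/2$-homology sphere for all large $j$.

The idea of destroying flats by branching goes back to Gromov \cite{Gro87}; see also Brady \cite{Bra99}. Our proof of item (i) combines versions of the smoothing of cone angles in \cite{GT87} and of the cusp closing in \cite{BH96,Sch89}. The extra difficulty is that the cusp cannot be enlarged in the direction of $Q_k$: the usual way to do so is to pass to a deep finite cover, and then we would lose control of the homology. Hence the core has to become negatively curved after an arbitrarily small perturbation. This is carried out in Section~\ref{sec:curv}. Section~\ref{sec:proofs} contains the proofs of all the other statements above, and Section~\ref{sec:open} lists some open problems.

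\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
We follow Milnor \cite{Mil68}. All homology has coefficients in $\F_\ell$. By Alexander duality $U=Y\setminus B$ has the homology of a circle, with $H_1(U)$ generated by the meridian. As $\alpha$ is nonzero modulo $\ell$, the prime $\ell$ does not divide $d$. So $\Sigma=\Sigma_k(Y,B)$ is defined for the values of $k$ in the statement.

Let $U_k$ and $U_\infty$ be the $k$-fold and the infinite cyclic covers of $U$, and let $t$ generate the deck group of $U_\infty$. Each $H_j=H_j(U_\infty)$ is a finitely generated module over the principal ideal domain $\F_\ell[t^{\pm1}]$, and there is an exact sequence
$$
\cdots\to H_j\xrightarrow{\ t^k-1\ }H_j\to H_j(U_k)\to H_{j-1}\to\cdots .
$$
For $k=1$ it shows that $t-1$ is surjective on $H_+=\bigoplus_{j\ge1}H_j$. Hence $H_+$ has no free summand, so it is finite and $t-1$ is invertible on it. If $k$ is prime to the order of $t$ on $H_+$, then $t$ acts as a power of $t^k$, so $t^k-1$ is invertible too. The same holds if $k$ is a power of $\ell$, because then $t^k-1=(t-1)^k$.

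In both cases $U_k$ has the homology of a circle. The integral class $\alpha/k$ on $U_k$ takes the value $d$ on the meridian of $B\subset\Sigma$. So this meridian generates $H_1(U_k)$, and $H_1(\Sigma)=0$. If $n=5$, then also $H_2(B)=0$ and $H_2(\Sigma,B)\cong H^3(U_k)=0$, so $H_2(\Sigma)=0$. Poincar\'e duality gives the remaining groups.
\end{proof}

We now recall Martelli's example. Let $\zeta=e^{2\pi i/5}$, and let $\lambda=-\zeta^2-\zeta^3$ be the golden ratio. Two non-conjugate complex embeddings identify $\Z[\zeta]$ with a lattice in $\C^2$; let $\mathbb T$ be the quotient torus. The maps $z\mapsto\zeta z$ and $z\mapsto-\bar z$ of $\Z[\zeta]$ generate a dihedral group $D$ of order $10$ acting on $\mathbb T$. Multiplication by $\lambda$ is an automorphism $\varphi$ of $\mathbb T$ that commutes with $D$. On $\C^2$ it is the linear map $\operatorname{diag}(\lambda,-\lambda^{-1})$.

\begin{theorem}[Martelli {\cite[Theorems 6 and 7, and the construction following them]{Mar25}}]\label{thm:martelli}
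The quotient $\mathbb T/D$ is homeomorphic to $S^4$. Its singular set is a torus $T$, which is locally flat except at five points, where the link of $(S^4,T)$ is $(S^3,K)$. The map $\varphi$ acts on $T$ by the matrix $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$.

Let $S^4_\circ$ and $T_\circ$ be the complements of the five points in $S^4$ and $T$, and let $F$ be the cyclic triple cover of $S^4_\circ$ branched along $T_\circ$. Then $\varphi$ lifts to a homeomorphism $\tilde\varphi$ of $F$ whose mapping torus is homeomorphic to a complete hyperbolic $5$-manifold of finite volume.
\end{theorem}

This manifold has two cusps, since $\varphi$ has two orbits on the five points. We change the monodromy so that there is only one orbit, and then divide by the deck group of $F$.

\begin{proof}[Proof of Lemma~\ref{lem:orbifold}]
\emph{A new monodromy.}
The five points are the images of the fixed points of $z\mapsto\zeta z$ in $\mathbb T$. These form a cyclic group of order $5$, generated by $c=(1-\zeta)^{-1}$. Since $-\bar c=c-1$, the point $c$ is fixed by $D$. Since $\lambda\equiv-2$ modulo $1-\zeta$, we have $\varphi^4(c)=c$. Therefore the affine map
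$$
\psi(z)=\varphi^4(z)+c
$$
commutes with $D$, permutes the five points cyclically, and satisfies $\psi^5=\varphi^{20}$. It induces a homeomorphism of $(S^4,T)$ that preserves both orientations. Let $(X,X_T)$ be its mapping torus on $(S^4_\circ,T_\circ)$. We claim that
\begin{equation}\label{eq:circle}
X\to S^1\text{ and }X_T\to S^1\text{ are $\F_\ell$-homology equivalences for }\ell\ne5 .
\end{equation}
By the Wang sequence, we must check that $\psi_*-1$ is invertible on the reduced $\F_\ell$-homology of the two fibers. Let $I=\Z^5/\Z(1,1,1,1,1)$, with $\psi_*$ permuting the coordinates cyclically. On $I$ the determinant of $\psi_*-1$ is $\pm5$. The only reduced homology of $S^4_\circ$ is $H_3\cong I$, and there is an exact sequence
$$
0\to I\to H_1(T_\circ;\Z)\to H_1(T;\Z)\to0 .
$$
The torus $T$ is the homeomorphic image of the subtorus of $\mathbb T$ fixed by $z\mapsto-\bar z$, which contains $c$. So $\psi$ acts on $H_1(T;\Z)$ as $\varphi^4$ does, by $\left(\begin{smallmatrix}5&3\\3&2\end{smallmatrix}\right)$, and there $\det(\psi_*-1)=-5$. This proves \eqref{eq:circle}.

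\smallskip
\emph{The group.}
Let $\tau$ generate the deck group of $F\to S^4_\circ$. By Alexander duality $H_1(S^4\setminus T;\Z)\cong\Z$, so $\psi$ lifts to a homeomorphism $\tilde\psi$ of $F$ that normalizes $\langle\tau\rangle$. We have $\tilde\psi^5=\tilde\varphi^{20}\tau^i$ for some $i$. As $\operatorname{Aut}(\Z/3)$ has order $2$, the map $\tau$ commutes with $\tilde\varphi^{20}$, hence with $\tilde\psi^5$, hence with $\tilde\psi$. Moreover $\tilde\psi^{15}=\tilde\varphi^{60}$.

Let $N$ be the mapping torus of $\tilde\psi$. The group $\langle\tau\rangle$ acts on $N$, with quotient $X$ and fixed set $X_T$. By Theorem~\ref{thm:martelli}, the $15$-fold cyclic cover $N_0$ of $N$ is a hyperbolic manifold of finite volume. In particular the universal cover $Z$ of $N$ is contractible. Let $\Gamma$ be the group of all lifts to $Z$ of the powers of $\tau$, and let $\Gamma_0=\pi_1(N_0)$. The subgroup $\Gamma_0$ is the kernel of the natural map $\Gamma\to\Z/3\times\Z/15$. By Mostow--Prasad rigidity, the conjugation action of $\Gamma$ on $\Gamma_0$ defines a homomorphism
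$$
\iota\colon\Gamma\to\Isom(\HH^5)
$$
that extends the inclusion of $\Gamma_0$. Its kernel is finite and its image is a lattice.

Since $\pi_1(N)$ is torsion-free, every nontrivial finite subgroup of $\Gamma$ has order $3$. The fixed set of such a subgroup is a union of components of the preimage of $X_T$ in $Z$, and each component is the product of $\R$ with a cover of $T_\circ$. By Smith theory \cite[Chapter III]{Bre72} the fixed set is nonempty and $\F_3$-acyclic. A noncompact $\F_3$-acyclic surface is a plane, so the fixed set is a single, contractible component. Since $X_T$ is connected, it also follows that all subgroups of order $3$ are conjugate.

\smallskip
\emph{The cusp.}
In the mapping torus of $\psi$ on $(S^4,T)$, the five points sweep out one circle, which covers the base five times. The return map of this circle at the origin is induced by $\operatorname{diag}(\lambda^{20},\lambda^{-20})$. The linear maps $\operatorname{diag}(\lambda^{s},\lambda^{-s})$, $0\le s\le20$, commute with $D$ and join the return map to the identity. Hence the circle has a neighborhood of the form $\operatorname{cone}(S^3,K)\times S^1$. So the orbifold $Z/\Gamma$ has one end, with a neighborhood $E\times S^1\times(0,1)$. This gives a homomorphism
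$$
P=\Lambda\times\Z\to\Gamma,
$$
and the generator of the factor $\Z$ has degree $\pm5$ over the base circle.

The preimage of this neighborhood in $N_0$ consists of product neighborhoods of the ends of $N_0$. Their fundamental groups inject in $\Gamma_0$, as the maximal parabolic subgroups. This has two consequences. First, the kernel of $P\to\Gamma$ is finite, and hence trivial, as $P$ is crystallographic. Second, the components of the preimage of the neighborhood in $Z$ correspond $\Gamma$-equivariantly, through their stabilizers in $\Gamma_0$, to the parabolic fixed points. So there is one $\Gamma$-orbit of parabolic fixed points, and $P$ is the stabilizer of one of them.

If $\ker\iota$ were nontrivial, it would be normal of order $3$, and therefore the only subgroup of order $3$ in $\Gamma$. But $\Lambda$ has infinitely many such subgroups. So $\iota$ is injective, and we set $O=\HH^5/\Gamma$.

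By Bieberbach's theorem, the action of $P$ on a horosphere is affinely conjugate to the product action of $\Lambda\times\Z$ on $\R^3\times\R$. The point group acts irreducibly on $\R^3$ and trivially on $\R$. So the two factors are orthogonal, and the metric on the first is a multiple of the standard one. This proves (ii). Every element of order $3$ is conjugate into $\Lambda$, so it is a rotation about a subspace of codimension two in $\HH^5$. Point stabilizers have order at most $3$, so distinct such subspaces are disjoint. This proves (i).

\smallskip
\emph{The homology.}
The space $Z$ has the equivariant homotopy type of a $\Gamma$-CW complex, as one sees by replacing $\tilde\psi$ with a $\tau$-equivariant cellular approximation. Both $Z$ and $\HH^5$ have finite stabilizers, and in both every finite subgroup has a contractible fixed set. Thus both are classifying spaces for proper actions of $\Gamma$, and they are $\Gamma$-homotopy equivalent \cite{Luc05}. Passing to quotients, we get a homotopy equivalence of pairs $(|O|,S)\simeq(X,X_T)$. The circle $\{p\}\times S^1$ represents the generator of the factor $\Z$ of $P$, so it has degree $\pm5$ over the base circle. Now (iii) follows from \eqref{eq:circle}.
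\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:homology}]
The manifold $Y$ is obtained from the truncated $|O|$ by attaching a $2$-handle along $\{p\}\times S^1$ and then a handle of top index. The manifold $B$ is obtained from the truncated $S$ in the same way. By Lemma~\ref{lem:orbifold}(iii), both are $\F_\ell$-homology spheres for every $\ell\ne5$.

In the cover $Y_k\to Y$ a meridian of $K$ generates the deck group, so the preimage of $S^3\times D^2$ is $Q_k\times D^2$. Apply Lemma~\ref{lem:cover} to $(Y,B)$ and to $(S^3,K)$, and then to $(Y_k,Q_k)$. Doing this for the given prime $\ell$ proves (i). Doing it for each prime factor of $m$ proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Fix a large prime $k$. By Corollary~\ref{cor:homology}(ii) and Theorem~\ref{thm:main}(i), for all large primes $q$ the manifold $M=M_{k,q}$ is a negatively curved $\Z/m$-homology sphere with an isometry of order $q$. A nontrivial isometry of a closed negatively curved manifold is not homotopic to the identity, so $\Out(\pi_1M)$ has an element of order $q$. On the other hand, this group is finite for every closed negatively curved manifold of dimension at least $3$ \cite[5.4.A]{Gro87}. Hence each homotopy type occurs for only finitely many $q$.
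\end{proof}

\section{Proof of Theorem~\ref{thm:main}(i): metrics of negative curvature}\label{sec:curv}

Fix $k\ge4$, and write $Q=Q_k$, $W=Y_k\setminus Q$ and $A=k/3>1$. The manifold $W$ is a $k$-fold cyclic cover of $|O|$ branched along $S$. So it has a hyperbolic cone metric, with cone angle $2\pi A$ along a copy of $S$. Outside a compact set this metric is
\begin{equation}\label{eq:cusp}
dt^2+e^{2t}(g_E+d\theta^2)\qquad\text{on }(-\infty,3]\times Q\times S^1,
\end{equation}
where $g_E$ is the flat cone metric pulled back from $E$, suitably scaled.

The plan is to use the excess cone angle twice. On $Q$, it lets us replace $g_E$ by a smooth metric $g_0$ that is a limit of negatively curved metrics. On $W$, it lets us remove the singularity in such a way that $g_0$ appears deep in the cusp. We then perturb $g_0$, pass to the $q$-fold cover, and close the cusp.

\subsection*{Step 1: Metrics on the core}
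Choose $\varepsilon>0$ so that the closed $3\varepsilon$-neighborhoods of the rotation axes of $\Lambda$ are pairwise disjoint; in Step 2 we may take it smaller. Let $(z,s,\omega)$ be cylindrical coordinates about an axis, with $s$ the distance to the axis. Near its singular circle,
$$
g_E=dz^2+ds^2+A^2s^2d\xi^2,\qquad \xi=\omega/A\in\R/2\pi\Z .
$$
Here $z$ and $\xi$ are defined up to additive constants, which do not affect the tensors below.

For small $\delta>0$, round off the corner of $\max\{r,A(r-\delta)\}$ to get a smooth convex function $f$ on $[0,\infty)$ with
$$
f(r)=r\ \text{ near }0,\qquad f(r)=A(r-\delta)\ \text{ for }r\ge\varepsilon/2 .
$$
Remove the solid torus $s\le2\varepsilon$ from $Q$, and put in its place the solid torus with metric
\begin{equation}\label{eq:tube}
dz^2+dr^2+f(r)^2d\xi^2,\qquad 0\le r\le2\varepsilon+\delta,
\end{equation}
glued by $s=r-\delta$. The result is a smooth metric $g_0$ on $Q$ with nonpositive curvature.

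\begin{lemma}\label{lem:perturb}
There is a smooth symmetric $2$-tensor $h$ on $Q$ such that $g_0+\eta h$ has negative sectional curvature for all small $\eta>0$.
\end{lemma}

\begin{remark}
The lemma reflects the fact that $E$ is a rescaled limit of hyperbolic cone manifolds with smaller cone angles, see Hilden, Lozano and Montesinos \cite{HLM95} and Porti \cite{Por98}. We need only a first-order form of this fact, which we prove directly.
\end{remark}

\begin{proof}[Proof of Lemma~\ref{lem:perturb}]
For a tangent $2$-plane $\Pi$, let $\dot K_h(\Pi)$ be the derivative at $\eta=0$ of its sectional curvature when $\eta h$ is added to the metric. It is linear in $h$. Call $\Pi$ \emph{flat} if its curvature for $g_0$ is zero. By compactness, it suffices to find $h$ with $\dot K_h(\Pi)<0$ for every flat $\Pi$. Flat planes are maxima of the sectional curvature, so $\dot K_h$ vanishes on them whenever $h$ is locally a Lie derivative of the metric.

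\smallskip
\emph{Away from the axes.}
Let $g$ be the Euclidean metric of $\R^3$, let $e_1,\dots,e_4$ be unit vectors along the four diagonals, and let $g^{(j)}$ be the pullback of the metric of the plane $e_j^\perp$ by orthogonal projection. The axes parallel to $e_j$ project to a doubly periodic discrete set $Z_j\subset e_j^\perp$. Let $v_j$ be the periodic solution with mean zero of
$$
\Delta v_j=1-b\sum_{p\in Z_j}\delta_p ,
$$
where $\Delta$ is the sum of the two second derivatives, $\delta_p$ is the Dirac mass at $p$, and the constant $b$ makes the mean of the right side zero. Near a point of $Z_j$, the function $v_j$ is a multiple of $\log s$ plus a smooth function.

Adding $2\eta v_jg^{(j)}$ to $g$ changes the first factor of $e_j^\perp\times\R e_j$ conformally. Off the axes, this factor acquires Gauss curvature $-\eta\Delta v_j+O(\eta^2)=-\eta+O(\eta^2)$. So the curvature of a plane with unit normal $n$ has derivative $-\langle n,e_j\rangle^2$. Since $\sum_j\langle n,e_j\rangle^2=4/3$, the tensor
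$$
h=\tfrac32\sum_{j=1}^4v_jg^{(j)}
$$
satisfies $\dot K_h\equiv-1$ off the axes. It is $\Lambda$-invariant, because the $v_j$ are uniquely determined by the set of axes.

\smallskip
\emph{A normal form near an axis.}
The smooth tensor $h_0=s^2dz^2+\frac13s^4d\omega^2$ also satisfies $\dot K_{h_0}\equiv-1$. Indeed, it is the derivative at $\eta=0$ of the metrics
$$
\cosh^2(\sqrt\eta\, s)\,dz^2+ds^2+\eta^{-1}\sinh^2(\sqrt\eta\, s)\,d\omega^2,
$$
which have constant curvature $-\eta$. On the solid cylinder $s<3\varepsilon$ about an axis $L$ we can therefore write
$$
h=2c_0\log s\,(ds^2+s^2d\omega^2)+h_0+h_1 ,
$$
where $c_0$ is a constant and $h_1$ is smooth across $L$. The first term equals $\Lie_{V_0}g+2c_0s^2d\omega^2$, where $V_0=c_0(s\log s-s)\partial_s$. It does not change the curvature to first order, as $\log s$ is harmonic. Hence $\dot K_{h_1}\equiv0$. By Saint-Venant's theorem, a smooth symmetric tensor with vanishing linearized curvature on a convex open subset of $\R^3$ is a Lie derivative of $g$. So $h_1=\Lie_{V_1}g$ for a vector field $V_1$ on the cylinder.

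No element of $\Lambda$ reverses $L$, since it would fix a point of $L$ and have even order. So the stabilizer $\Lambda_L$ is generated by the rotation of order $3$ and a screw motion $\gamma$. Both preserve $h_1$. After averaging, $V_1$ is invariant under the rotation. Then $\gamma_*V_1-V_1$ is a Killing field invariant under the rotation, so it is a constant linear combination of $\partial_z$ and $\partial_\omega$. As $\gamma$ shifts $z$ by a nonzero constant, there is such a combination $V$ for which $V_1-zV$ is $\Lambda_L$-invariant.

Multiply $V_0+V_1-zV$ by a function of $s$ that is $1$ for $s\le\frac52\varepsilon$ and $0$ near $3\varepsilon$. Subtract from $h$ the Lie derivative of $g$ along this field, and do the same equivariantly at all the axes. The new tensor, still called $h$, is $\Lambda$-invariant, satisfies $\dot K_h\equiv-1$, and for $0<s\le\frac52\varepsilon$ equals
\begin{equation}\label{eq:normal}
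s^2dz^2+\left(\tfrac13s^4+2c_0s^2\right)d\omega^2+\Lie_{zV}g .
\end{equation}

\smallskip
\emph{Extension over the solid torus.}
Pull $h$ back to the complement in $Q$ of the solid torus $r<\varepsilon$. For $\varepsilon\le r\le2\varepsilon+\delta$, formula \eqref{eq:normal} reads
\begin{equation}\label{eq:extend}
h=2\nu\,dz^2+2f\mu\,d\xi^2+\Lie_{zV}g_0,
\end{equation}
where
$$
\nu=\tfrac12(r-\delta)^2,\qquad \mu=A\left(\tfrac16(r-\delta)^3+c_0(r-\delta)\right).
$$
The field $V$ is a constant combination of $\partial_z$ and $\partial_\xi$, so it is a Killing field of \eqref{eq:tube}. Hence $\Lie_{zV}g_0$ is twice the symmetric product of $dz$ with the form dual to $V$. This is a well-defined smooth tensor on the whole solid torus.

Choose a compact interval $J\subset(0,\varepsilon)$ on which $f''>0$; it exists because $A>1$. On $[\varepsilon,2\varepsilon+\delta]$ the functions $\nu'$, $\nu''$ and $\mu''$ are positive. Extend $\nu$ to $[0,\varepsilon]$ so that $\nu''>0$ and $\nu'$ is a positive multiple of $r$ near $0$. Extend $\mu$ so that $\mu=r^3$ to the left of $J$ and $\mu''>0$ to the right of $J$, with no condition on $J$ itself. Then \eqref{eq:extend} extends $h$ smoothly to all of $Q$.

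It remains to check flat planes $\Pi$ in the solid torus, and for these we may drop the Lie derivative. The rest of \eqref{eq:extend} is the derivative at $\eta=0$ of the metrics
$$
(1+\eta\nu)^2dz^2+dr^2+(f+\eta\mu)^2d\xi^2 .
$$
Their curvature operators are diagonal, so the curvature of $\Pi$ is a convex combination of
$$
K_{rz}=-\frac{\eta\nu''}{1+\eta\nu},\qquad
K_{\xi z}=-\frac{\eta\nu'\,(f'+\eta\mu')}{(1+\eta\nu)(f+\eta\mu)},\qquad
K_{r\xi}=-\frac{f''+\eta\mu''}{f+\eta\mu}.
$$
The first two vanish at $\eta=0$ and have negative derivative. At a point where $f''>0$, a flat plane contains $\partial_z$, so $K_{r\xi}$ does not occur in the combination. A point where $f''=0$ lies outside $J$, so there $K_{r\xi}$ also vanishes at $\eta=0$ and has negative derivative. All three derivatives have negative limits as $r\to0$. Thus $\dot K_h(\Pi)<0$ in every case.
\end{proof}

\subsection*{Step 2: Smoothing the cone metric}
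The tube about $S$ is thin, and its width tends to zero in the cusp. So we smooth at a scale that varies along $S$.

\begin{lemma}\label{lem:smooth}
The manifold $W$ has a smooth metric of negative sectional curvature which, outside a compact set, equals
$$
dt^2+e^{2t}(g_1+d\theta^2)\qquad\text{on }(-\infty,-1]\times Q\times S^1,
$$
where $g_1$ is a metric of negative sectional curvature on $Q$.
\end{lemma}

\begin{proof}
Let $x$ be the hyperbolic sine of the distance to $S$. Near $S$ the cone metric is locally
$$
g_H+A^2x^2d\xi^2,\qquad\xi\in\R/2\pi\Z,
$$
where $g_H$ is the hyperbolic metric on a half-space $H\subset\HH^4$ whose boundary corresponds to $S$. In the cusp \eqref{eq:cusp} we have $x=e^ts$. In the hyperboloid model of $H$, both $x$ and $e^t$ are restrictions of linear functions. Hence
$$
\Hess x=x\,g_H,\qquad \Hess e^t=e^tg_H .
$$
Choose a smooth concave function $\kappa$ on $[0,\infty)$ that is the identity on $[0,e]$ and is constant on $[e^2,\infty)$. Let $u=\kappa(e^t)$ in the cusp, and extend $u$ to $W$ as a constant. Concavity gives $\kappa''\le0$ and $e^t\kappa'(e^t)\le\kappa(e^t)$, so
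\begin{equation}\label{eq:u}
\Hess u\le u\,g_H .
\end{equation}
Put $y=x/u$. Note that $y=s$ where $t\le1$. As the remaining part of $W$ is compact, we may take $\varepsilon$ so small that $\{y\le3\varepsilon\}$ is a tubular neighborhood of $S$ on which the description above is valid.

Fix a smooth nondecreasing function $\chi$ that is $0$ on $[0,\varepsilon]$ and $1$ on $[2\varepsilon,\infty)$, and let $\rho(y)=y+\delta\chi(y)$. Fix also a smooth function $\beta(t)$ that is $1$ for $t\le0$ and $0$ for $t\ge1$, extended by zero outside the cusp. On the tubular neighborhood define
$$
G=g_H+u^2f(\rho(y))^2\,d\xi^2+\beta(t)\,e^{2t}\left(\rho'(y)^2-1\right)dy^2 .
$$
For $y\ge2\varepsilon$ this is the original metric, so $G$ extends to all of $W$. Close to $S$ it equals $g_H+x^2d\xi^2$, which is a smooth hyperbolic metric. We check the curvature in three regions.

\smallskip
\emph{The region $y\le\varepsilon$.}
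Here $G=g_H+\sigma^2d\xi^2$ with $\sigma=uf(x/u)$. By the warped product formulas \cite{BO69}, the curvature operator is $-1$ on $\bigwedge^2TH$ and is $-\sigma^{-1}\Hess\sigma$ on $TH\wedge\partial_\xi$. Since $f$ is convex and $f(0)=0$, we have $f-yf'\le0$. Together with \eqref{eq:u}, this gives
\begin{align*}
\Hess\sigma&=f'\Hess x+(f-yf')\Hess u+\frac{f''}{u}(dx-y\,du)^2\\
&\ge\bigl(xf'+u(f-yf')\bigr)g_H=\sigma\,g_H .
\end{align*}
So the curvature is at most $-1$.

\smallskip
\emph{The region $t\le0$.}
Substituting $r=\rho(y)$ and comparing with \eqref{eq:tube}, we find that $G=dt^2+e^{2t}(g_0+d\theta^2)$. Since $g_0+d\theta^2$ has nonpositive curvature, the curvature of $G$ is again at most $-1$.

\smallskip
\emph{The rest of $W$.}
Here $G$ differs from the hyperbolic metric only on the compact set obtained from $\{\varepsilon\le y\le2\varepsilon\}$ by removing $\{t<0\}$. This set does not depend on $\delta$, and on it $f(\rho(y))=A(y-\delta+\delta\chi(y))$. So on this set $G$ converges in $C^2$ to the hyperbolic metric as $\delta\to0$. Fix $\delta$ so small that the curvature of $G$ is negative.

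\smallskip
Finally, take the tensor $h$ of Lemma~\ref{lem:perturb} for this $\delta$, and add $\eta\,\beta(t+1)\,e^{2t}h$ to $G$. Nothing changes outside $\{t\le0\}$. On the compact set $-1\le t\le0$ the curvature stays negative when $\eta>0$ is small. For $t\le-1$ the metric has the stated form with $g_1=g_0+\eta h$, so its curvature there is at most $-1$.
\end{proof}

\subsection*{Step 3: Closing the cusp}
After shifting $t$ and rescaling $g_1$ and $\theta$, the end of $W$ is $(-\infty,0]\times Q\times\R/l\Z$ with the metric $dt^2+e^{2t}(g_1+d\theta^2)$. The number $l>0$ does not depend on $q$.

Lift the metric of Lemma~\ref{lem:smooth} to the $q$-fold cyclic cover $M_{k,q}\setminus Q$ of $W$. The integral class that defines this cover vanishes on $Q$, which is a rational homology sphere, and its value on the circle factor is prime to $q$. So the end of the cover is $(-\infty,0]\times Q\times\R/ql\Z$. We recover $M_{k,q}$ by discarding the part $t<-2$ and collapsing the circles at $t=-2$.

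Suppose that $ql>4\pi$. Choose smooth functions $a_1,a_2$ on $[-2,0]$, with positive second derivatives on $(-2,0]$, that equal $e^t$ near $0$ and satisfy
$$
a_1=\tfrac12\cosh(t+2),\qquad a_2=\tfrac{2\pi}{ql}\sinh(t+2)\qquad\text{near }-2 .
$$
They exist because in each case the slope of the chord lies strictly between the slopes at the two ends:
$$
0<\tfrac14<1,\qquad \tfrac{2\pi}{ql}<\tfrac12<1 .
$$
On $-2\le t\le0$ use the metric
$$
dt^2+a_1(t)^2g_1+a_2(t)^2d\theta^2 .
$$
It is smooth on $Q\times D^2$, as the total angle at $t=-2$ is $2\pi$, and it agrees with the lifted metric near $t=0$. Its curvature operator preserves the splitting into $\partial_t\wedge TQ$, $\ \partial_t\wedge\partial_\theta$, $\ \partial_\theta\wedge TQ$ and $\bigwedge^2TQ$. On these summands it equals, respectively,
$$
-\frac{a_1''}{a_1},\qquad-\frac{a_2''}{a_2},\qquad-\frac{a_1'a_2'}{a_1a_2},\qquad\frac{\mathcal R_1-(a_1')^2}{a_1^2},
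$$
where $\mathcal R_1$ is the curvature operator of $g_1$. The first three are negative, and equal $-1$ near $t=-2$. The operator $\mathcal R_1$ is negative definite, because $g_1$ has negative sectional curvature and $\dim Q=3$.

We have obtained a smooth metric of negative sectional curvature on $M_{k,q}$. It is invariant under the deck group, which acts on $Q\times D^2$ by rotating the disc. This proves Theorem~\ref{thm:main}(i), with any $q_0>4\pi/l$. \qed

\section{Concluding remarks}\label{sec:Open}\label{sec:open}
The prime $5$ cannot be avoided in our construction. As $S^4_\circ$ is simply connected, we have $\pi_1(Y)\cong\Z/5$. Both branched covers are totally ramified, so $\pi_1(M_{k,q})$ surjects onto this group.

\begin{prob}
Is there a negatively curved \emph{integral} homology $5$-sphere?
\end{prob}

For fixed $k$ and large $q$, the manifold $M_{k,q}$ is not homotopy equivalent to a hyperbolic manifold, by an argument of the kind used in \cite{GT87}. Indeed, its simplicial volume is $O(q)$. If it were homotopy equivalent to a hyperbolic manifold, then by Mostow rigidity the lifts of the deck group would form a lattice in $\Isom(\HH^5)$ of bounded covolume with an element of order $q$. Wang's finiteness theorem \cite{Wan72} allows this for only finitely many $q$. Our metrics also come with no good pinching bound.

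\begin{prob}
Is there a rational homology $5$-sphere of constant curvature $-1$? Are there examples with curvature arbitrarily close to $-1$?
\end{prob}

Finally, we used that $E$ is a flat orbifold with hyperbolic branched covers, and this ties the construction to dimension $5$.

\begin{prob}
Are there negatively curved rational homology spheres in every odd dimension? Is there one in dimension $4$?
\end{prob}

\begin{thebibliography}{HKM98}

\bibitem[BH96]{BH96}
S.~A. Bleiler and C.~D. Hodgson.
Spherical space forms and Dehn filling.
\emph{Topology}, 35:809--833, 1996.

\bibitem[BO69]{BO69}
R.~L. Bishop and B.~O'Neill.
Manifolds of negative curvature.
\emph{Trans. Amer. Math. Soc.}, 145:1--49, 1969.

\bibitem[Bra99]{Bra99}
N.~Brady.
Branched coverings of cubical complexes and subgroups of hyperbolic groups.
\emph{J. London Math. Soc. (2)}, 60:461--480, 1999.

\bibitem[Bre72]{Bre72}
G.~E. Bredon.
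\emph{Introduction to compact transformation groups}.
Academic Press, 1972.

\bibitem[Dun88]{Dun88}
W.~D. Dunbar.
Geometric orbifolds.
\emph{Rev. Mat. Univ. Complut. Madrid}, 1:67--99, 1988.

\bibitem[Eme14]{Eme14}
V.~Emery.
On compact hyperbolic manifolds of Euler characteristic two.
\emph{Algebr. Geom. Topol.}, 14:853--861, 2014.

\bibitem[Gro87]{Gro87}
M.~Gromov.
Hyperbolic groups.
In \emph{Essays in group theory}, MSRI Publ. 8, pages 75--263. Springer, 1987.

\bibitem[GT87]{GT87}
M.~Gromov and W.~Thurston.
Pinching constants for hyperbolic manifolds.
\emph{Invent. Math.}, 89:1--12, 1987.

\bibitem[HKM98]{HKM98}
H.~Helling, A.~C. Kim, and J.~L. Mennicke.
A geometric study of Fibonacci groups.
\emph{J. Lie Theory}, 8:1--23, 1998.

\bibitem[HLM95]{HLM95}
H.~M. Hilden, M.~T. Lozano, and J.~M. Montesinos-Amilibia.
On a remarkable polyhedron geometrizing the figure eight knot cone manifolds.
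\emph{J. Math. Sci. Univ. Tokyo}, 2:501--561, 1995.

\bibitem[IMM23]{IMM23}
G.~Italiano, B.~Martelli, and M.~Migliorini.
Hyperbolic $5$-manifolds that fiber over $S^1$.
\emph{Invent. Math.}, 231:1--38, 2023.

\bibitem[Kir78]{Kir78}
R.~Kirby.
Problems in low dimensional manifold theory.
In \emph{Algebraic and geometric topology}, Proc. Sympos. Pure Math. 32, Part 2, pages 273--312. Amer. Math. Soc., 1978.

\bibitem[L\"uc05]{Luc05}
W.~L\"uck.
Survey on classifying spaces for families of subgroups.
In \emph{Infinite groups: geometric, combinatorial and dynamical aspects}, Progr. Math. 248, pages 269--322. Birkh\"auser, 2005.

\bibitem[Luo88]{Luo88}
F.~Luo.
The existence of $K(\pi,1)$ $4$-manifolds which are rational homology $4$-spheres.
\emph{Proc. Amer. Math. Soc.}, 104:1315--1321, 1988.

\bibitem[Mar25]{Mar25}
B.~Martelli.
A $4$-dimensional pseudo-Anosov homeomorphism.
arXiv:2511.10530, 2025.

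\bibitem[Mil68]{Mil68}
J.~W. Milnor.
Infinite cyclic coverings.
In \emph{Conference on the Topology of Manifolds}, pages 115--133. Prindle, Weber \& Schmidt, 1968.

\bibitem[Neo24]{Neo24}
C.~Neofytidis.
Strongly chiral rational homology spheres with hyperbolic fundamental groups.
arXiv:2411.05604, 2024.

\bibitem[Por98]{Por98}
J.~Porti.
Regenerating hyperbolic and spherical cone structures from Euclidean ones.
\emph{Topology}, 37:365--392, 1998.

\bibitem[RT05]{RT05}
J.~G. Ratcliffe and S.~T. Tschantz.
Some examples of aspherical $4$-manifolds that are homology $4$-spheres.
\emph{Topology}, 44:341--350, 2005.

\bibitem[Sch89]{Sch89}
V.~Schroeder.
A cusp closing theorem.
\emph{Proc. Amer. Math. Soc.}, 106:797--802, 1989.

\bibitem[Szc83]{Szc83}
A.~Szczepa\'nski.
Aspherical manifolds with the $\mathbb Q$-homology of a sphere.
\emph{Mathematika}, 30:291--294, 1983.

\bibitem[Wan72]{Wan72}
H.-C. Wang.
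Topics on totally discontinuous groups.
In \emph{Symmetric spaces}, pages 459--487. Dekker, 1972.

\bibitem[Zim90]{Zim90}
B.~Zimmermann.
On the Hantzsche--Wendt manifold.
\emph{Monatsh. Math.}, 110:321--327, 1990.

\end{thebibliography}

\end{document}
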